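# Unstable eigenvalues of smooth implosions for the isentropic Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The smooth self-similar implosions of the isentropic Euler equations are conjectured, on numerical grounds, to have unstable modes even in radial symmetry. We prove this in the two regimes in which such implosions have been constructed. The first consists of the three-dimensional profiles of Buckmaster, Cao-Labora and Gómez-Serrano, for every $\gamma>1$. The second consists of all profiles with nearly critical blow-up speed, for every $d\ge2$ and $\gamma>1$. In the second regime we prove a Weyl law with bounded remainder for the real unstable eigenvalues. We deduce nonlinear instability, modulo symmetries, under perturbations that are arbitrarily small in $C^\infty$.

## 1. Introduction

Consider the isentropic Euler equations in $\mathbb R^d$, $d\ge2$, with adiabatic exponent $\gamma>1$. Put $\ell=2/(\gamma-1)$, and for $r>1$ put $\delta=r-1$. Write the velocity and sound speed at $(t,\mathbf x)$ as $r^{-1}(T-t)^{1/r-1}(U,C)(\tau,y)$, where $\tau=-r^{-1}\log(T-t)$ and $y=e^\tau\mathbf x$. Then $V=(U,C)$ solves
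$$
\begin{aligned}
U_\tau+\delta U+(y+U)\cdot\nabla U+\ell C\nabla C&=0,\\
C_\tau+\delta C+(y+U)\cdot\nabla C+\ell^{-1}C\,\nabla\!\cdot U&=0 .
\end{aligned}\tag{1.1}
$$
The critical speed is
$$
r_*=\frac{d+\ell}{\ell+\sqrt d}\quad(\ell\le d),\qquad r_*=1+\frac{d-1}{(1+\sqrt\ell)^2}\quad(\ell\ge d).
$$
A *smooth profile* is a radial stationary solution $\bar V\in C^\infty(\mathbb R^d)$ of (1.1) with $C>0$ and $1<r<r_*$. We scale it so that its first sonic sphere, where $|y+U|=C$, is $|y|=1$. Let $a>0$ be the radial derivative of $|y+U|-C$ there, and set
$$
\Lambda=\tfrac12\big(d+1-(\ell+1)\delta\big),\qquad \kappa=\Lambda/a-1,\qquad \Lambda_*=\Lambda|_{r=r_*}>1 .
$$
The number $\kappa$ is the *regularity threshold*, called $k(r)$ in [3] and $A$ in [6]. It tends to infinity exactly when $r\to r_*$.

Let $\partial_\tau-\mathcal L$ be the linearization of (1.1) at $\bar V$, and let $Y_m$ be a spherical harmonic of degree $m$. We call $\lambda$ an *eigenvalue of degree $m$* if $\mathcal L\Phi=\lambda\Phi$ for some nonzero $\Phi=(\nabla(\psi Y_m),\varphi Y_m)$ that is $C^\infty$ near the closed unit ball, with $\psi,\varphi$ radial. Scaling and time translation give the radial eigenvalues $0$ and $r$. Their eigenfunctions span the same space as $\bar V$ and $y\cdot\nabla\bar V$, and they are not true instabilities.

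### Previous results

*Existence.* Merle, Raphaël, Rodnianski and Szeftel [11] constructed smooth profiles along sequences $r_j\to r_*$, for $\ell\ne d$ under a nondegeneracy condition. For $d=3$, such sequences were obtained for $\gamma=7/5$ by Buckmaster, Cao-Labora and Gómez-Serrano [3], and for $\gamma=5/3$ by Shao, Wang, Wei and Zhang [13]. In addition, [3, Theorem 1.1] gives a smooth profile with $3<\kappa<4$ for $d=3$ and every $\gamma>1$.

*Stability.* The works [12, 3, 4] prove stability of finite codimension in Sobolev spaces of high order, without determining the codimension. Biasi [2] found unstable modes numerically. Chen, Shkoller and Vicol [5] record the resulting conjecture that these implosions are unstable even in radial symmetry.

The strongest rigorous result I know is due to Cicortas, Rodnianski and Sandine [6]. For all known profiles, they prove shock formation under perturbations that are small in $C^{\lfloor\kappa\rfloor}$. Their mechanism amplifies derivatives of order less than $\kappa$ along the sonic cone, where higher derivatives are damped. This leaves open whether there is a smooth unstable eigenfunction beyond the symmetry modes, and whether instability persists above the threshold, where the stability theory is set.

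### New results

**Theorem 1.** Fix $d\ge2$, $\gamma>1$, $m\ge0$ and a compact interval $I\subset(0,\Lambda_*)$. There are $\kappa_0$ and $M_0$ such that every smooth profile with $\kappa>\kappa_0$ satisfies
$$
\Big|\#\{\text{eigenvalues of degree } m \text{ in } I\}-(\kappa+1)\frac{|I|}{\Lambda}\Big|\le M_0 .
$$
In particular, in each degree, including the radial one, there are at least $(1-o(1))\kappa$ distinct positive eigenvalues as $r\to r_*$.

**Theorem 2.** Let $d=3$ and $\gamma>1$. Every smooth profile with $3<\kappa<4$ has a radial eigenvalue $\lambda$ with
$$0<(\kappa-2)a<\lambda<(\kappa-1)a<r .$$

**Theorem 3.** Suppose a smooth profile has a radial eigenvalue $\lambda>0$ with $\lambda\ne r$. Let $\mathbb B$ be a closed ball about $0$ of radius slightly larger than $1$. There are $\epsilon_0>0$ and smooth radial solutions $V_j$ of (1.1) on $[0,T_j]\times\mathbb B$ such that
$$
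V_j(0)\to\bar V\ \text{ in } C^\infty(\mathbb B),\qquad
\inf_{\alpha,\beta>0}\|V_j(T_j)-\alpha\bar V(\beta\,\cdot)\|_{C^1(|y|\le1)}\ge\epsilon_0 .
$$

The family $\alpha\bar V(\beta\,\cdot)$ accounts for all changes of scale and of blow-up time. Thus the profiles of [3, Theorem 1.1], and all but finitely many members of each sequence in [11, 3, 13], are linearly and nonlinearly unstable at every level of regularity.

The constant $\kappa_0$ is not explicit, and I do not treat the remaining values of $\kappa$. I also do not claim that the solutions in Theorem 3 form shocks.

### Method

We use the oscillation principle of Howard [8], which builds on the hyperplane index of Baird, Cornwell, Cox, Jones and Marangell [1]. Real eigenvalues of a non-self-adjoint problem are zeros of a form $\omega_1$. One counts them through the winding of $[\omega_1:\omega_2]\in\mathbb{RP}^1$ for a well-chosen second form $\omega_2$, and the difficulty is to control the common zeros.

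For Theorem 1, continuation around the sonic point gives $\omega_2+i\omega_1=e^{i\pi(\Lambda-\lambda)/a}\mathcal B(\lambda)$. We show that $\mathcal B$ has boundedly many zeros and bounded winding. For Theorem 2, we find the direction of rotation at two consecutive Frobenius resonances. The eigenvalues in Theorem 1 are analogous to the zero-damped modes of nearly extremal black holes [9]. Theorem 3 uses Grenier's method [7].

Notation introduced in Sections 3–5 is local to each section.

## 2. The profile and the linearized equation

Put $n=d-1$, $D=d-\ell\delta$ and $2\mu=D-1+\delta$, so that $\Lambda=D-\mu$. Let $x=\log|y|$, and let a prime denote $d/dx$. For a radial stationary solution write
$$
y+U=by,\qquad C^2=|y|^2S,\qquad c=bC'/C,\qquad g=\ell c .
$$
With $e(b)=D-db$ and $\Pi(b)=nb^2-2\mu b+\delta$, the stationary equations are
$$
b'=e-g,\qquad S'=2S(c/b-1),\qquad (S-b^2)\,g=b\,\Pi(b).\tag{2.1}
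$$

Let $1<r\le r_*$. Then $(1+\sqrt\ell)^2\delta\le n$, so $\Pi$ has real roots $0<b_3\le b_2$, and $(\ell+1)\delta<n$. Put $b_0=D/d$ and $b_5=D/(d+\ell)$. Direct computation gives $\mu/n<b_0<1$, $\Pi(b_0)=(1-b_0)(b_0+\delta)$, and
$$
\Pi(b_5)=\frac{\ell(dr^2-D^2)}{(d+\ell)^2},\qquad
\frac{b_2+b_3}2-b_5=\frac{(\ell-d)(n-(\ell+1)\delta)}{2n(d+\ell)} .
$$
Hence $\max(b_3,b_5)\le b_2<b_0$, with equality only for $r=r_*$. There are three cases.

- If $\ell<d$, then $b_3<b_5=b_2$ at $r=r_*$.
- If $\ell>d$, then $b_5<b_3=b_2$ at $r=r_*$.
- If $\ell=d$, then $b_5=(b_2+b_3)/2$ for all $r$, and the three points merge at $r=r_*$.

Set $\Xi=\ell b-e=(d+\ell)(b-b_5)$ and $p=nb_2-\mu$.

The next lemma is essentially known [11]. We prove it in the form needed here.

**Lemma 1.** For $1<r\le r_*$ there is a unique orbit of (2.1) that is smooth at $y=0$ with $C(0)>0$. It depends continuously on $r$. Along it $b$ decreases from $b_0$ to $b_2$, and
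$$e<g<\ell b\qquad\text{while } b_2<b<b_0.\tag{2.2}$$
A smooth profile reaches $b=b_2$ at its first sonic sphere and is analytic near the closed unit ball. At $x=0$,
$$
a=b+e-g-c,\qquad ag=p(g-e),\qquad \Lambda=p+b+e,\tag{2.3}
$$
and $a<\kappa a$ are the two roots of $X^2-\Lambda X+p(b-e/\ell)$.

*Proof.* In the variables $(b,1/S)$, the orbit is a branch of the unstable manifold of the saddle $(b_0,0)$, whose exponents are $-d$ and $2$. This gives uniqueness, continuity in $r$, and analyticity in $|y|^2$ at the origin. Near the origin, $g$ is asymptotic to a positive multiple of $|y|^2$, and $e'=d(g-e)$ gives $e\sim dg/(d+2)$. So (2.2) holds initially.

For $b>b_2$, the function $g/b=\Pi/(S-b^2)$ increases in $b$ and decreases in $S$. On $g=\ell b$ we have $S'=0$ and $b'<0$. On $g=e$ we have $b'=0$ and $S'<0$. Thus (2.2) persists.

Next, $(\log bS^{\ell/2})'=-\Xi/b$ and $bS^{\ell/2}>b_2^{\ell+1}$. So every level in $(b_2,b_0)$ is reached at a finite $x$. If $r<r_*$ the same holds for $b_2$, and $S=b^2$ there by (2.1) and (2.2).

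Differentiating the last equation of (2.1) at that point gives (2.3), and $0\le a<p$. Eliminating $g$ gives $(p-a)(b+e-a)=(1+1/\ell)pe$, which is the stated quadratic. The quadratic is positive at $0$ and negative at $p$, so $a$ is its smaller root and $a>0$. In particular $b'(0)\ne0$.

As a function of $b$, $g$ solves an equation $(b-b_2)g_b=f(b,g)$ with $f$ analytic. Smooth solutions of such Briot–Bouquet equations are analytic. ∎

Now let $\omega=\lambda+r-2$ and $L=m(m+d-2)$. For a velocity perturbation $\nabla(\psi Y_m)$, the linearized Bernoulli law is $\ell C\varphi=-(\omega\psi+b\psi')$. The linearized continuity equation then reads
$$
S\big(\psi''+(d-2+g/b)\psi'-L\psi\big)=(b\partial_x+\lambda-2c)(b\partial_x+\omega)\psi .
$$
Equivalently,
$$
(S-b^2)\psi''+B\psi'-E\psi=0,\tag{2.4}
$$
where $E=LS+\omega(\lambda-2c)$ and
$$
\begin{aligned}
B&=S(d-2+g/b)-b(b'+\lambda+\omega-2c)\\
&=(S-b^2)'+(S-b^2)\big(d+(g-2c)/b\big)+2b(\Lambda-\lambda).
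\end{aligned}\tag{2.5}
$$
Let $\psi_\lambda$ be the solution regular at the origin, normalized by $S^{m/2}\psi_\lambda\to1$ there. It is entire in $\lambda$ and continuous in $r\le r_*$.

Since $(S-b^2)'(0)=-2ab$, the point $x=0$ is a regular singular point with exponents $0$ and
$$N=(\Lambda-\lambda)/a .$$
Apart from the single case $m=0$, $\omega=0$, the number $\lambda$ is an eigenvalue if and only if $\psi_\lambda$ is analytic at $x=0$.

**Lemma 2.** If $1<r\le r_*$ and $\lambda\ge2$, then $E$, $\psi_\lambda$ and $\psi_\lambda'$ are positive where $b_2<b<b_0$. For a smooth profile and $\lambda\ge\max(2,\Lambda)$, the function $\psi_\lambda$ is not analytic at $x=0$.

*Proof.* We have $E>0$ because $c<b<1$. The other two signs hold near the origin. At a first zero of $\psi_\lambda'$, (2.4) would give $\psi_\lambda''>0$, which is impossible. Finally, an analytic solution satisfies $B\psi'=E\psi$ at $x=0$, and $B<0$ there when $\lambda\ge\Lambda$. ∎

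For $m=0$ we also use $(\phi_1,\phi_2)=(\omega\psi,b\psi')$. Put $s=S/b^2-1$ and $A=b+b'-c$. Then $A=a$ at $s=0$, and $\partial:=b\,d/dx=-2A(1+s)\,d/ds$. Equation (2.4) becomes
$$
\partial\phi_1=\omega\phi_2,\qquad
s\,\partial\phi_2+\big[2aN-2A+s(D-2A-2c)\big]\phi_2=(\lambda-2c)\phi_1 .\tag{2.6}
$$
The velocity perturbation is $\phi_2\,y/(b|y|^2)$, and $\ell C\varphi=-\phi_1-\phi_2$. With these identifications, (2.6) is equivalent to the radial eigenvalue equation for every $\lambda$, including $\omega=0$.

The solution $\phi^0=(\psi_\lambda,b\psi_\lambda'/\omega)$ is regular at the origin and entire in $\lambda$. Let $\phi^1$ be the power series solution at $s=0$ with $\phi^1_1(0)=1$. It is meromorphic in $\lambda$, with at most simple poles at $N=1,2,\dots$. Away from these points, the radial eigenvalues are the zeros of
$$\mathcal D=\det(\phi^0,\phi^1),$$
evaluated at a fixed $x<0$. By Lemma 2, $\mathcal D\not\equiv0$.

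## 3. Proof of Theorem 1

### Step 1. A normal form that is uniform as $r\to r_*$

Let $b_*$ be the value of $b_2$ at $r=r_*$. Put
$$\xi=b-\max(b_3,b_5),\qquad \xi_2=b_2-\max(b_3,b_5).$$
Let $k=1$ if $\ell\ne d$ and $k=2$ if $\ell=d$. By the three cases in Section 2, for any constant $K>0$,
$$
\tfrac Kk\,\xi(\xi^k-\xi_2^k)=\chi\,\Pi\,\Xi,
$$
where $\chi$ is analytic in $b$, continuous in $r$, and positive at $(b_*,r_*)$.

Put $\alpha=K\xi_2^k$ and $H=\pi/\alpha$, so that $H\to\infty$ as $r\to r_*$. Define a new independent variable $t$ by
$$
K\xi^k=\frac{\alpha}{1-e^{\alpha t}},\qquad 0\le\operatorname{Im}t\le H,\qquad 0\le\arg\xi\le\pi/k .
$$
Then $db/dt=\chi\Pi\Xi$ and $|\xi|^k\le \mathrm{const}\cdot(\alpha+|t|^{-1})$. The variable $z=e^{\alpha t}$ is a real-analytic coordinate at the sonic point. The negative $t$-axis corresponds to the subsonic side $z>0$. The top edge $\operatorname{Im}t=H$, where $b$ is again real, corresponds to $z<0$.

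Define $\theta$ by $g=e+\theta\,\Xi$. By (2.2), $0<\theta<1$ on the subsonic part of the profile. We regard $g$, $S=b^2+b\Pi/g$ and $b'=-\theta\Xi$ as functions of $(b,\theta)$. Since $dS/db=2S(1-\theta)/(\ell b\theta)$ along the profile,
$$
\frac{d\theta}{dt}=\chi F,\qquad
F=\frac{g^2}{b}\Big[2b+\frac{(b\Pi)_b}{g}-\frac{2S(1-\theta)}{\ell b\theta}\Big]+\Pi\,\big(d-(d+\ell)\theta\big).\tag{3.1}
$$
By (2.4), $q=\psi'/\psi$ satisfies
$$
\frac{dq}{dt}=J\big[Bq-E+(S-b^2)q^2\big],\qquad J=\frac{\chi g}{b\theta},\tag{3.2}
$$
with $B$ given by the first line of (2.5).

At $(b_*,r_*)$ we have $\Pi=0$, and either $p=0$ or $g=e=\ell b$. Therefore
$$
F=2g^2\Big[1+\frac pe-\frac{1-\theta}{\ell\theta}\Big]
$$
there. This has a unique zero $\theta_*\in(0,1)$, and it has the sign of $\theta-\theta_*$. In both cases $(1+1/\ell)g=b+e$ at $\theta_*$.

Choose $K$ so that $\chi=\theta_*/(2g)$ at $(b_*,\theta_*,r_*)$. At that point,
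$$
\partial_\theta(\chi F)=\frac{g}{\ell\theta_*}=b+e+p=\Lambda_*,\qquad J=\frac1{2b_*},\qquad B=2b_*\zeta,
$$
where $\zeta:=\Lambda_*-\lambda$. So the right side of (3.2) equals $\zeta(q-q_*)$ there, with $q_*=E_*/(2b_*\zeta)$ and $E_*$ the value of $E$ at that point. When $\zeta=-1$ we have $\lambda>2$, so $q_*(-1)<0$.

### Step 2. A Riccati solution that is real on the supersonic side

Let $Z_1$ be a compact subset of
$$\{0<\operatorname{Re}\zeta<\Lambda_*,\ \arg\zeta<\pi/6\}$$
whose interior is connected and contains $\Lambda_*-I$ and $e^{-i\pi/3}$. Let $Z_2$ be the closed $\frac14$-neighborhood of the arc $\{e^{i\phi}:-\pi\le\phi\le-\pi/3\}$. Fix $\nu$ with $\max_{Z_1}\operatorname{Re}\zeta<\nu<\Lambda_*$, and fix $0<\rho_2<|q_*(-1)|$.

Now choose, in this order, $\varepsilon$ small, $\rho_1$ small, $R$ large, and $r$ close to $r_*$. Consider the region
$$|t|\ge R/2,\qquad |\theta-\theta_*|\le\rho_1,\qquad |q-q_*|\le2\rho_2,\qquad \zeta\in Z_1\cup Z_2.$$
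There (3.1) and (3.2) take the form
$$
\frac{d\theta}{dt}=\Lambda_*(\theta-\theta_*)+f_1(t,\theta),\qquad
\frac{dq}{dt}=\zeta(q-q_*)+f_2(t,\theta,q),
$$
with
$$
|f_i|\le\varepsilon\rho_i,\qquad |\partial_\theta f_1|+|\partial_qf_2|\le\varepsilon,\qquad \rho_1|\partial_\theta f_2|\le\varepsilon\rho_2 .
$$
Differentiating the modulus along a segment gives the following fact.

**(C)** Along a segment with unit direction $\iota$ satisfying $\operatorname{Re}(\Lambda_*\iota)<-\varepsilon$, the disc $|\theta-\theta_*|\le\rho_1$ is forward invariant. The difference of two solutions in the region is multiplied by at most $\exp(\operatorname{Re}(\Lambda_*\Delta t)+\varepsilon|\Delta t|)$. The same holds for $q$, along a given $\theta$, with $\zeta,\rho_2$ in place of $\Lambda_*,\rho_1$.

For real $\theta\in(0,1)$ with $|\theta-\theta_*|\ge\rho_1$, and $(b,r)$ near $(b_*,r_*)$, the function $F$ has the sign of $\theta-\theta_*$ and is bounded away from zero. So, as $t$ decreases, the profile enters $|\theta-\theta_*|\le\rho_1$ within a bounded time and stays there. Enlarging $R$, we may assume that it satisfies this bound for all real $t\le t_0:=-R$. From now on $\theta(t)$ denotes the profile.

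Let $t_1$ and $t_2$ be the points where the rays from $t_0$ with directions $e^{2\pi i/3}$ and $e^{\pi i/3}$ meet the top edge. Let $W_j$ be the part of the closed strip on or to the left of the segment $[t_0,t_j]$. Then $W_1\subset W_2\subset\{|t|\ge R/2\}$.

By (C), applied along rays from $t_0$, the function $\theta$ extends holomorphically to $W_1$ with $|\theta-\theta_*|\le\rho_1$. By Lemma 1 it is real-analytic in $z$ at $z=0$. Hence it is real on the top edge of $W_1$.

For $\zeta\in Z_1$, let $(\theta^+,q^+)$ solve (3.1)–(3.2) with value $(\theta_*,q_*)$ at $t_2$. Apply (C) along the rays from $t_2$ with directions $-e^{i\phi}$, $0\le\phi\le\pi/3$. The solution exists on $W_2$ and stays in the discs of radii $\rho_1$ and $\rho_2$. It is real on the top edge when $\zeta$ is real.

On $W_1$ we have $|t-t_0|\le2|\operatorname{Re}(t-t_0)|$, so (C) also gives
$$|\theta-\theta^+|\le2\rho_1e^{\nu\operatorname{Re}(t-t_0)}.$$
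Consider on $W_1$ the equation
$$
w(t)=\int_0^\infty e^{\zeta u}\big[f_2(\cdot,\theta,q^++w)-f_2(\cdot,\theta^+,q^+)\big](t-u)\,du .
$$
If $3\varepsilon<\nu-\max_{Z_1}\operatorname{Re}\zeta$, its right side is a contraction on the set of continuous functions, holomorphic in the interior, with $|w|\le\rho_2e^{\nu\operatorname{Re}(t-t_0)}$. Let $w$ be the fixed point and put $\hat q=q^++w$. Then:

- $\hat q$ solves (3.2) along the true profile on $W_1$;
- $|\hat q-q_*|\le2\rho_2$, and $\hat q$ is holomorphic in $\zeta\in\operatorname{int}Z_1$;
- $\hat q$ is real on the top edge when $\zeta$ is real.

### Step 3. The eigenvalue condition

Let $\psi^\flat=z^N(1+O(z))$ be the Frobenius solution with exponent $N$, and put $v=\psi^\flat/(\psi^\flat)'$. Then $v\to0$ as $t\to-\infty$, and
$$dv/dt=-J\big[Bv-Ev^2+S-b^2\big].$$
For real $t\le t_0$ and $\zeta\in Z_1$, $\operatorname{Re}(JB)$ is bounded below by a positive constant. Also $S-b^2$ is as small as we wish, by the choice of $R$ and $r$. So a small disc about $v=0$ is forward invariant, and we may assume $|\hat qv|\le\frac12$ at $t_0$. Define
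$$
\mathcal B(\lambda)=\frac{\psi_\lambda'-\hat q\,\psi_\lambda}{1-\hat q\,v}\bigg|_{t=t_0}.
$$
As $r\to r_*$, we have $b(t_0)\to b_*+(KR)^{-1/k}>b_*$. By Lemma 1, $(\psi_\lambda,\psi'_\lambda)(t_0)$ converges, locally uniformly in $\lambda\in\mathbb C$, to its value at that level for $r=r_*$. Hence the functions $\mathcal B$ are holomorphic and uniformly bounded for $\zeta\in\operatorname{int}Z_1$.

We claim that, for $\lambda\in I$,
$$
\psi_\lambda\text{ is analytic at the sonic point}\iff \operatorname{Im}\big(e^{i\pi N}\mathcal B(\lambda)\big)=0.\tag{3.3}
$$
Since $N>0$, every solution of (2.4) has a limit as $z\to0$ in $0\le\arg z\le\pi$. This limit vanishes only for multiples of $\psi^\flat$. Both statements also hold when $N$ is an integer.

The solution $\hat\psi=\exp\int_0^x\hat q\,dx$ has limit $1$ and is real for small $z<0$. Write $\psi_\lambda=\mathsf A\hat\psi+\mathsf B\psi^\flat$. The coefficient $\mathsf A$ is the limit of $\psi_\lambda$, so it is real. Evaluating at $t_0$ gives $\mathsf B=\mathcal B/(\psi^\flat)'(t_0)$, with a real nonzero denominator.

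The continuation of $\psi_\lambda$ through the upper half $z$-plane therefore satisfies
$$\operatorname{Im}\psi_\lambda=\operatorname{Im}(e^{i\pi N}\mathsf B)\,|z|^N(1+O(z))\qquad\text{for } z<0.$$
If $\psi_\lambda$ is analytic, this vanishes. Conversely, if it vanishes, then $\psi_\lambda$ is bounded and real on both sides of $z=0$. Schwarz reflection and the removable singularity theorem show that it is analytic. This proves (3.3).

### Step 4. No limit of $\mathcal B$ vanishes identically

For $\zeta\in Z_2$, let $\check q$ solve (3.2) along the profile on the segment from $t_1$ to $t_0$, with $\check q(t_1)=q_*$. Since $\operatorname{Re}(\zeta e^{2\pi i/3})\ge\frac14$, (C) gives $|\check q-q_*|\le\rho_2$. For $\zeta$ near $e^{-i\pi/3}$, where $\hat q$ is also defined, (C) gives
$$|\check q(t_0)-\hat q(t_0)|\le2\rho_2e^{-H/8}.$$

Take any sequence of smooth profiles with $r\to r_*$. By Montel's theorem, along a subsequence, $\hat q(t_0)$, $\check q(t_0)$ and $\mathcal B$ converge locally uniformly on the interiors of their domains. Call the limits $\hat q_\infty$, $\check q_\infty$ and $\mathcal B_\infty$. The first two agree near $e^{-i\pi/3}$.

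Suppose $\mathcal B_\infty\equiv0$. Then the limiting regular solution satisfies $\psi_\lambda'=\check q_\infty\psi_\lambda$ at $t_0$ for $\zeta$ near $e^{-i\pi/3}$, and hence on all of $\operatorname{int}Z_2$. At $\zeta=-1$ we have $\operatorname{Re}\check q_\infty\le q_*+\rho_2<0$. This contradicts Lemma 2. So $\mathcal B_\infty\not\equiv0$.

### Step 5. Counting

It suffices to bound the remainder in Theorem 1 along the subsequence just chosen, since the original sequence was arbitrary.

By Hurwitz's theorem, near $I$ each $\mathcal B$ is a polynomial of bounded degree times a holomorphic function that is uniformly bounded above and below. So $\mathcal B$ has $O(1)$ zeros in $I$, and off these zeros $\arg\mathcal B$ has total variation $O(1)$.

Put $\Theta=\pi N+\arg\mathcal B$ and $\mathcal B^*(\lambda)=\overline{\mathcal B(\bar\lambda)}$. On $I$,
$$
a|\mathcal B|^2\,\partial_\lambda\Theta=-\pi\mathcal B\mathcal B^*+\frac a{2i}\big(\mathcal B^*\partial_\lambda\mathcal B-\mathcal B\,\partial_\lambda\mathcal B^*\big).
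$$
The right side is holomorphic near $I$. Since $a\to0$, it converges to $-\pi\mathcal B_\infty\mathcal B_\infty^*\not\equiv0$, so it too has $O(1)$ zeros in $I$.

After removing $O(1)$ points, $I$ therefore splits into $O(1)$ intervals on which $\Theta$ is strictly monotone. The total variation of $\Theta$ is $\pi|I|/a+O(1)$. By (3.3), the number of eigenvalues in $I$ is $|I|/a+O(1)$. Since $1/a=(\kappa+1)/\Lambda$, this is the stated estimate. Letting $I$ exhaust $(0,\Lambda_*)$ gives the last assertion. ∎

## 4. Proof of Theorem 2

Let $d=3$ and $3<\kappa<4$. We show that $\mathcal D$, as a function of $N$, has positive residues at $N=2$ and $N=3$.

### 4.1 Parameter bounds

In this subsection all profile quantities are evaluated at the sonic point. Put
$$
P=\frac pa,\quad \beta=\frac ba,\quad h=-\frac{b'}a,\quad \sigma=\frac ca,\quad u=\beta-P,\quad v=2-P,\quad\varepsilon=\frac{hu}{2P}.
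$$
By (2.3), $g/a=Ph$, and
$$
\beta=1+h+\sigma,\qquad \kappa=P+Ph+\sigma=2P-1+u+(P-1)h,\qquad \mu/a=P+2u.\tag{4.1}
$$

**Lemma 3.** We have $\Lambda>1.6$, $(\kappa-1)a<r$, and
$$1.7<P<\tfrac94,\qquad 0<u<\min(\sigma,\tfrac23),\qquad 0<h<1 .$$
If $v<0$, then $|v|<u/2$, $|v|<\sigma/7$ and $u<5\sigma/9$.

*Proof.* Let $\vartheta=b_3=b-p=au>0$. Then $\mu=b+\vartheta$ and $\delta=2b\vartheta$. Hence
$$e=(1-b)(1+2\vartheta),\qquad \ell\delta=2(1-b)(1-\vartheta).$$
So $e/\ell=\chi\vartheta$ with $\chi=b(1+2\vartheta)/(1-\vartheta)$, and
$$
\tilde p:=b-\frac e\ell=b\,\frac{1-2\vartheta-2\vartheta^2}{1-\vartheta}.
$$
By Lemma 1, $p\tilde p=\kappa\Lambda^2/(\kappa+1)^2$ and $\Lambda=p+b+e>1+p$. Thus $\Lambda^2>4p$, and $\kappa<4$ gives $b>\tilde p>0.64$. Since $b<1$, this forces $\vartheta<0.21$, and then
$$0.64(1+4\vartheta)<\chi<1.8 .$$
It follows that
$$\tilde p-p=\vartheta(1-\chi)<0.36\vartheta-2.56\vartheta^2<0.0127.$$
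So $p>0.98\tilde p>0.62$ and $\Lambda>1.62$. Also $P^2=\kappa p/\tilde p>2.94$ and $u<5\vartheta/\Lambda<2/3$.

In the normalized variables,
$$P^2-\kappa=Pu(\chi-1),\qquad (P-1)\sigma=\chi Pu .$$
If $P\ge9/4$, then (4.1) gives $u<1/2$, so $P-4/P<0.4$, which is false. Hence $P<9/4$ and $\sigma>0.64\cdot1.8\,u>u$. Then $h<P-1$ by (4.1). So $(1+h)^2<\kappa$, and $h<1$.

If $v<0$, then $\chi>1$, so $u<5\sigma/9$. Moreover
$$|v|(P+2)<Pu(\chi-1)=(P-1)\sigma(1-1/\chi),$$
which gives both bounds on $|v|$.

Finally, $(\Lambda-r)/a=P-2u(2b-1)<P-u/2<2$. This says that $(\kappa-1)a<r$. ∎

We will also use the consequences $\beta<3$, $P+2u<7/2$, $v<0.3$ and $\varepsilon<h/5$.

### 4.2 Taylor coefficients of the profile

Put $W=-b'$. From (2.1), $A=D-2b-g-c$, $W=g+3b-D$, and
$$
2A(1+s)\,b_s=bW,\qquad A(1+s)\,(sg)_s=(2b-\mu-sg/2)\,W .\tag{4.2}
$$
Equations (4.2) and (2.6) are homogeneous in the quantities $a,b,g,c,A,W,D,\mu,\lambda,\omega$. In Sections 4.2 and 4.3 we divide all of these by $a$. Write
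$$
b=\beta+\beta_1s+\beta_2s^2+\cdots,\qquad (g,c)=(Ph,\sigma)(1-g_1s-g_2s^2+\cdots),
$$
$$
2b-\mu-sg/2=P(1+\pi_1s+\pi_2s^2+\cdots).
$$
Let $\Gamma=Ph+\sigma=\kappa-P$. For $j=1,2$, the coefficients of $s^j$ in $A$ and $W$ are $A_j=\Gamma g_j-2\beta_j$ and $W_j=3\beta_j-Phg_j$.

Expanding (4.2) gives $\beta_1=\beta h/2$, $\pi_1=h/2+2\varepsilon<1$, and
$$
\begin{gathered}
A_1+1+2\beta_2/\beta_1=h/2+W_1/h,\qquad A_1+1-2g_1=\pi_1+W_1/h,\\
A_2+A_1-2g_1(A_1+1)-3g_2=\pi_2+(\pi_1W_1+W_2)/h .
\end{gathered}
$$
Hence $\beta_2=-\beta_1(g_1+\varepsilon)$ and $\pi_2=-\pi_1g_1-\beta h\varepsilon/P$. Substituting, we obtain
$$
(\kappa-2)g_1=\tfrac32\beta-1+\pi_1+\beta h,\qquad A_1=\tfrac32\beta-1+\pi_1+vg_1,\tag{4.3}
$$
$$
(\kappa-3)(g_1+g_2)=Mg_1+h\big(\tfrac74\beta-\tfrac12g_1\big)+\beta\varepsilon\big(\tfrac32-h-\tfrac hP\big),\tag{4.4}
$$
where
$$
M=\tfrac{3P-2}2(1-h)+u\big(\tfrac32-2h+\tfrac hP\big)+v(2g_1-1).
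$$
Using $D=\kappa+1+P+2u$, we also have
$$K:=2A_1+2+2\sigma-D=2\sigma+v(h+2g_1)+4\varepsilon .$$

**Lemma 4.** We have $g_1\ge\frac32$, $A_1\ge\frac32$, $g_1+g_2>0$, and
$$\sigma<K<2\sigma+1.1+0.6g_1.$$

*Proof.* By (4.1) and (4.3),
$$
g_1=\frac{(\frac32P-1)+(P+\frac12)h+(\frac32+h+\frac hP)u}{(2P-3)+(P-1)h+u}.
$$
Comparing term by term gives $g_1\ge3/2$, and $g_1\le3$ when $v<0$. Also $g_1<5\beta/2$ by (4.3). The bounds on $A_1$ and $K$ now follow from Lemma 3, treating $v\ge0$ and $v<0$ separately.

If $v\ge0$, each term of $M$ is nonnegative. If $v<0$, then $\kappa<4$ gives $(P-1)(1-h)>3|v|+u$. Since $\frac{3P-2}{2(P-1)}>1.9$, we get
$$M>1.9(3|v|+u)-u/2-5|v|>0.$$
The last two terms of (4.4) sum to more than $\beta h/2-\beta h/10>0$. ∎

### 4.3 The two resonances

By (2.6), $q=\phi_2^1/\phi_1^1=q_0+q_1s+q_2s^2+\cdots$ solves
$$
-2As(1+s)q_s+\omega sq^2+[2N-2A+s(D-2A-2c)]q=\lambda-2c,
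$$
where $\lambda=\kappa+1-N$ and $\omega=P+2u-N$. Its first three orders are
$$
2(N-1)q_0=\kappa+1-N-2\sigma,\qquad 2(N-2)q_1=Q_1,\qquad 2(N-3)q_2=Q_2 .
$$
With $G=2+2A_1+K-2\omega q_0$, the right sides are
$$
\begin{aligned}
Q_1&=2\sigma g_1+Kq_0-\omega q_0^2,\\
Q_2&=2\sigma g_2+2(A_2+A_1-\sigma g_1)q_0+Gq_1\\
&=2(\sigma+\Gamma q_0)(g_1+g_2)+Gq_1-2\sigma g_1+2q_0\big[\beta h(g_1+\varepsilon-1)-\sigma g_1\big].
\end{aligned}\tag{4.5}
$$

**Lemma 5.** $Q_1>0$ at $N=2$, and $Q_2>0$ at $N=3$.

*Proof.* **The case $N=2$.** Here $q_0=(\kappa-1)/2-\sigma<3/2$ and $\omega=2u-v<3/2$.

Suppose $q_0\ge0$. If $v\ge0$, then $K\ge2\sigma$ and $\omega<2\sigma$. If $v<0$, then $K>\sigma$ and $\omega<4\sigma/3$. In both cases $K-\omega q_0>-\sigma$, so $Q_1\ge3\sigma-\frac32\sigma>0$.

Suppose $q_0=-\eta<0$. Then $\sigma>1$, and (4.1) gives $2\eta<u-h$. So $\eta<1/3<\sigma/3$. By Lemma 4,
$$\eta K+\omega\eta^2<\tfrac23\sigma+\tfrac\sigma3(1.1+0.6g_1)+\tfrac\sigma6=\sigma(1.2+0.2g_1)<2\sigma g_1 .$$
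Hence $Q_1>0$.

**The case $N=3$.** Here $q_0=(\kappa-2-2\sigma)/4<1/2$ and $-1.3<\omega<1/2$. The first term in the last line of (4.5) is positive, because
$$4(\sigma+\Gamma q_0)=Ph(\kappa-2)+\sigma(2P+2-\kappa)>0.$$
It remains to show that the other three terms have a positive sum.

Suppose $q_0\ge0$. Since $\omega=\beta+u-3<\sigma<K$, we get $q_1\ge\sigma g_1$ and $G\ge5$. The last term of (4.5) is at least $-\sigma g_1$. So the sum is at least $2\sigma g_1$.

Suppose $q_0=-\eta<0$. Then $\sigma>1/2$ and
$$4\eta=2\sigma+2-\kappa=\sigma+v-Ph.$$
Since $\sigma+v=1+u-h$, we have $\eta<5/12$. Since $4\eta<2\sigma-1$ and $4\eta<\sigma+0.3$, we also have $\eta<\sigma/3$. Therefore
$$
\eta K+\omega\eta^2<\tfrac56\sigma+\tfrac\sigma3(1.1+0.6g_1)+\tfrac5{72}\sigma<\sigma(1.3+0.2g_1).
$$
This gives $2q_1>\sigma(1.8g_1-1.3)>0.9\,\sigma g_1$. Also $2\omega\eta>-\sigma$, so $G>5$. Thus $Gq_1-2\sigma g_1>\sigma g_1/4$.

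Finally, $\beta h-\sigma=v+uh-4\eta<1-4\eta$. So the last term of (4.5) is at least
$$-2\eta(1-4\eta)g_1\ge-g_1/8>-\sigma g_1/4 .$$
The sum is again positive. ∎

### 4.4 Conclusion

Let $N=j+1$ with $j\in\{1,2\}$. Substitution in (2.4), using the second line of (2.5), gives the reflection identity
$$
\psi_\lambda(x)=\exp\Big(-\int_{-\infty}^x\frac{2b(\Lambda-\lambda)}{S-b^2}\Big)\,\psi_{2\Lambda-\lambda}(x).
$$
As $x\to0^-$, the exponential is asymptotic to a positive multiple of $|x|^N$.

We have $2\Lambda-\lambda=\Lambda+Na>\frac75\Lambda>2$. By Lemma 2, $\psi_{2\Lambda-\lambda}$ is positive and is not analytic at $0$. The exponents of its equation are $0$ and $-N$, so it is asymptotic to a positive multiple of $|x|^{-N}$. Hence $\phi^0_1=\psi_\lambda$ has a positive limit at the sonic point. The component $\phi^0_2$ is bounded there, since $N\ge2$.

The residue of $\phi^1$ at $N=j+1$ is a solution of (2.6) with
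$$\phi_1=O(s^{j+1}),\qquad \phi_2=\tfrac12Q_js^j+O(s^{j+1}).$$
By Lemma 5, its determinant with $\phi^0$, in the order defining $\mathcal D$, is positive for small $s>0$. A determinant of two solutions cannot change sign, so it is positive for all $x<0$.

Thus $\mathcal D\to+\infty$ as $N\downarrow2$, and $\mathcal D\to-\infty$ as $N\uparrow3$. So $\mathcal D$ has a zero with $2<N<3$, that is, with $(\kappa-2)a<\lambda<(\kappa-1)a$. Lemma 3 gives $(\kappa-1)a<r$. ∎

## 5. Proof of Theorem 3

Choose $\mathbb B$ so that $\bar V$ is analytic on $\mathbb B$ and $b>\sqrt S$ on $\mathbb B\cap\{|y|>1\}$. Let $\Phi$ be a real eigenfunction for $\lambda$. It is analytic on $\mathbb B$.

**Inhomogeneous equations.** Let $F$ be radial and analytic on $\mathbb B$, and consider the radial system $(\zeta-\mathcal L)w=F$. The Frobenius method gives a solution analytic at the origin and entire in $\zeta$. It also gives a solution analytic at the sonic point and meromorphic in $\zeta$, with poles only where $(\Lambda-\zeta)/a$ is a positive integer.

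Since $\mathcal D\not\equiv0$, we can match these two solutions by adding meromorphic multiples of the homogeneous solutions corresponding to $\phi^0$ and $\phi^1$. This gives a solution $w(\zeta)$ that is analytic on $\mathbb B$ and meromorphic in $\zeta$. For any real $\zeta_0$ and any integer $i\ge0$, the function
$$
\operatorname*{Res}_{\zeta=\zeta_0}\ \frac{i!\,e^{\zeta\tau}w(\zeta)}{(\zeta-\zeta_0)^{i+1}}
$$
is mapped by $\partial_\tau-\mathcal L$ to $\tau^ie^{\zeta_0\tau}F$. It equals $e^{\zeta_0\tau}$ times a polynomial in $\tau$ with analytic coefficients, and we may take it to be real.

**Approximate solutions.** The nonlinearity in (1.1) is quadratic. So for each $K$ we can recursively construct
$$
V^K=\bar V+e^{\lambda\tau}\Phi+\sum_{k=2}^Ke^{k\lambda\tau}\Phi_k(\tau),
$$
with each $\Phi_k$ polynomial in $\tau$. It solves (1.1) up to an error $O(e^{(K+1/2)\lambda\tau})$ as $\tau\to-\infty$, in every Sobolev norm on $\mathbb B$.

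**Exact solutions.** System (1.1) becomes symmetric hyperbolic when its second equation is multiplied by $\ell^2$. For $V$ close to $\bar V$, all characteristics leave $\mathbb B$ through its boundary. Hence no boundary condition is needed, and the boundary terms in the energy estimates have the favorable sign. Local existence and continuation follow from [10] and finite speed of propagation.

Fix an integer $s>d/2+1$. Let $V_j$ be the solution with $V_j=V^K$ at $\tau=-j$, and put $\mathcal E=V_j-V^K$. The standard energy estimate, in the $H^s$ norm weighted by the symmetrizer, gives
$$
\frac d{d\tau}\|\mathcal E\|_{H^s}\le C_0\|\mathcal E\|_{H^s}+C_Ke^{(K+1/2)\lambda\tau}.
$$
This holds while $\|\mathcal E\|_{H^s}+\|V^K-\bar V\|_{H^{s+1}}$ is below a fixed small constant, and $C_0$ does not depend on $K$.

Choose $K>C_0/\lambda$. By Gronwall's inequality and a continuity argument, there is $\tau_0$, independent of $j$, such that $V_j$ is smooth on $[-j,\tau_0]$ and
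$$
V_j(\tau)=\bar V+e^{\lambda\tau}\Phi+O(e^{3\lambda\tau/2})\quad\text{in }C^1(\mathbb B),\tag{5.1}
$$
uniformly in $j$. Also $V_j(-j)\to\bar V$ in $C^\infty(\mathbb B)$.

**Distance from the symmetry orbit.** Suppose $\alpha\bar V(\beta\,\cdot)$ is within $e^{\lambda\tau}$ of $V_j(\tau)$ in $C^1(|y|\le1)$. The profile has $C(0)>0$ and $\nabla\!\cdot U(0)=-\ell\delta\ne0$. Comparing these two quantities gives $|\alpha-1|+|\beta-1|=O(e^{\lambda\tau})$. Therefore $\alpha\bar V(\beta\,\cdot)-\bar V$ lies within $O(e^{2\lambda\tau})$ of $\operatorname{span}\{\bar V,\,y\cdot\nabla\bar V\}$.

Since $\lambda\notin\{0,r\}$, the function $\Phi$ is not in this span. By (5.1), the distance from $V_j(\tau)$ to the orbit is at least $c_0e^{\lambda\tau}$, with $c_0>0$ independent of $j$, for all sufficiently negative $\tau\ge-j$. Fix one such $\tau$ and translate time so that each solution starts at $0$. ∎
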